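\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Deformations preserving maximal sections]{Deforming a convex body without changing the volumes of its maximal sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every convex body in $\R^3$ with smooth boundary of positive curvature can be deformed so that its volume decreases while the areas of all its maximal sections stay the same. Thus the uniqueness that V.~Klee asked about in 1969 fails at every such body. In all dimensions $d\ge3$, near each smooth positively curved body that is centrally symmetric or belongs to a certain open dense set, the volumes and the positions of the maximal sections can be prescribed independently, and together they determine the body. In particular, we describe all smooth bodies near the ball whose maximal sections have constant volume.
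\end{abstract}

\maketitle

\section{Introduction}

Let $S={\mathbb S}^{d-1}$, $d\ge 3$, and let $\K^d$ be the class of convex bodies in $\R^d$ whose boundaries are infinitely smooth and have positive Gauss curvature. We identify a body $K$ with its support function $h_K$, so that $\K^d$ is an open convex subset of $C^\infty(S)$. All neighborhoods refer to this topology. The {\it maximal section function} of $K$ is
$$
M_K(u)=\max_{s\in\R}\,\vol_{d-1}\big(K\cap(u^\perp+su)\big),\qquad u\in S.
$$
For $K\in\K^d$ the maximum is attained at a single point $s=t_K(u)$. The function $M_K$ belongs to the space $C_e^\infty$ of smooth even functions on $S$, and $t_K$ belongs to the space $C_o^\infty$ of smooth odd ones.

An origin-symmetric body has $t_K\equiv0$, and no other origin-symmetric body has the same maximal section function, \cite{Ga}. Conversely, $t_K\equiv0$ forces the symmetry, by a theorem of Makai, Martini and \'Odor, \cite{MMO}.

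Klee, \cite{Kl}, asked whether $M_K$ determines an arbitrary convex body up to translations and the reflection in the origin, and whether a body with constant $M_K$ has to be a ball. The case $d=3$ has a physical meaning: the areas of the maximal sections of a Fermi surface are what one measures in the de Haas--van Alphen effect, \cite[Note 8.12]{Ga}.

Both answers are negative. Gardner, Ryabogin, Yaskin and Zvavitch, \cite{GRYZ}, found a symmetric and an asymmetric body with the same maximal section function. Nazarov, Ryabogin and Zvavitch, \cite{NRZ1}, constructed asymmetric bodies with constant $M_K$ in all dimensions. For even $d$ they also found pairs of bodies that share, in addition to $M_K$, the volumes of their central sections and projections, \cite{NRZ2}. All these examples are specially built bodies of revolution close to the ball. They do not tell us whether a {\it given} body is determined by its maximal sections, or how large the set of bodies with given $M_K$ is.

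We show that in dimension three the uniqueness fails at every body of our class.

\begin{theorem}\label{three}
For every $K\in\K^3$ there is a smooth curve $K_\ve\in\K^3$, $0\le\ve<\ve_0$, such that $K_0=K$, $M_{K_\ve}\equiv M_K$ for all $\ve$, and $\vol_3(K_\ve)$ is strictly decreasing. Near each $K_\ve$ with $\ve>0$, the set $\{L\in\K^3:M_L\equiv M_K\}$ is an infinite-dimensional smooth manifold.
\end{theorem}

The second theorem identifies, in all dimensions, the information that is missing from $M_K$.

\begin{theorem}\label{coord}
For every $d\ge3$ there is an open dense set $\mathcal G\subset\K^d$, containing all centrally symmetric bodies of $\K^d$, with the following property. The map
$$
L\mapsto (M_L,t_L)
$$
is a diffeomorphism from a neighborhood of each $K\in\mathcal G$ onto an open subset of $C_e^\infty\times C_o^\infty$. In particular, no body in $\mathcal G$ is determined by its maximal section function, even up to congruence.
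\end{theorem}

\begin{corollary}\label{cor}
Let $B\in\K^d$ be origin-symmetric. There are neighborhoods $\mathcal U$ of $B$ and $\mathcal V$ of $0\in C^\infty_o$ such that $L\mapsto t_L$ is a bijection from $\{L\in\mathcal U:M_L\equiv M_B\}$ onto $\mathcal V$. Some of these bodies $L$ are preserved by no isometry other than the identity.
\end{corollary}

When $B$ is the Euclidean ball, this describes all bodies near $B$ with $M_L\equiv M_B$: there is exactly one for each small odd function. In the examples of \cite{NRZ1} that function is rotation invariant and is supported on two narrow bands.

\begin{remark}
For $d\ge4$ we do not know whether a body outside $\mathcal G$ can be determined by $M_K$. Nor do we settle the question of Bonnesen, \cite[Problem 8.9(ii)]{Ga}, whether a body with constant $M_K$ and constant brightness is a ball.
\end{remark}

The proofs start from a geometric fact: the envelope of the maximal hyperplanes lies in the interior of the body. This is a strict infinitesimal form of the statement that any two maximal sections meet, which, to our knowledge, goes back to Meyer, \cite{Me}. It makes the linearization of $(M_K,t_K)$ elliptic at every body, however far from the ball. We then apply the Nash--Moser theorem. The idea of doing so by inverting a Radon transform composed with its adjoint comes from the work on Zoll metrics near the round one by Guillemin, \cite{Gu}, and by Ambrozio, Marques and Neves, \cite{AMN}. At an arbitrary body finitely many equations remain to be solved. For $d=3$ we solve them by finding a regular zero of their Hessian, as is done in control theory, \cite[Chapter 20]{AS}, using a rapid oscillation in the spirit of Nash, \cite{Na}.

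Section 2 contains the geometric lemmas and the linearization. Theorem \ref{coord} and Corollary \ref{cor} are proved in Section 3, and Theorem \ref{three} in Section 4. The facts about tame maps and three technical lemmas are collected in the Appendix.

\section{Reduction to a pair of Radon transforms}

We write $\langle\cdot,\cdot\rangle$ for the inner product in $L^2(S)$ and $\|\cdot\|_\alpha$ for the norm in the Sobolev space $H^\alpha(S)$. Put $J\psi(u)=\psi(-u)$, $\pi_e=(1+J)/2$ and $\pi_o=(1-J)/2$. The vector fields $u_j\partial_k-u_k\partial_j$, $j<k$, which generate the rotations, are denoted by $X_i$. The letter $\delta$ always stands for the Dirac function.

Let $K\in\K^d$. We drop the index $K$ when no confusion is possible. Let $x(\nu)$ be the boundary point with outer normal $\nu\in S$, and let $f(\nu)>0$ be the reciprocal of the Gauss curvature there, so that $f\,d\nu$ is the surface measure. For $u\in\R^d\setminus\{0\}$ put
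$$
A(u,s)=\int_K\delta(x\cdot u-s)\,dx.
$$
For $u\in S$ this is the volume of $K\cap(u^\perp+su)$. It is smooth as long as the hyperplane meets the interior of $K$. If $h$ is replaced by $h+\ve\phi$, the boundary moves with normal velocity $\phi$. Hence
\begin{equation}\label{var}
\partial_\ve A(u,s)=\int_S\delta(x(\nu)\cdot u-s)\,\phi f\,d\nu,\qquad \partial_\ve\vol_d(K)=\langle f,\phi\rangle .
\end{equation}

\begin{lemma}\label{concave}
Fix $u\in S$, and let $C_s\subset u^\perp$ be the orthogonal projection of $K\cap(u^\perp+su)$. Suppose that $A(u,s_0)>0$ and $\partial_sA(u,s_0)=0$. If $\ell\not\equiv0$ is an affine function on $u^\perp$ that is nonnegative on $C_{s_0}$, then
$$
\frac{d^2}{ds^2}\Big|_{s=s_0}\int_{C_s}\ell<0 .
$$
\end{lemma}

\begin{proof}
Assume that $s_0=0$. Let $g_s$ be the support function of $C_s$, and let $\dot g,\ddot g$ be its derivatives in $s$ at $0$. For a unit vector $\theta\perp u$, the graph of $s\mapsto g_s(\theta)$ is a part of the boundary of the projection of $K$ to $\operatorname{span}(u,\theta)$. This projection has positive curvature, so $\ddot g<0$.

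For small $s$, let $\widetilde C_s$ be the body with support function $g_0+s\dot g$, and put $W(s,c)=\int_{\widetilde C_s}(\ell+c)$. By the chain rule, the derivative in question equals
$$
W_{ss}(0,0)+\int_{\partial C_0}\ell(y)\,\ddot g(n(y))\,dy,
$$
where $n(y)$ is the outer normal. The integral is negative, so it is enough to show that $W_{ss}(0,0)\le0$.

Fix $c>0$. The set $\{(s,y):y\in\widetilde C_s\}$ is convex, so $W$ is log-concave near $(0,c)$ by Pr\'ekopa's theorem that marginals of log-concave functions are log-concave, \cite{Pr}. At that point $W_c>0$, $W_{cc}=0$ and $W_{sc}=\partial_sA(u,0)=0$. Choose $\kappa$ with $W_s+\kappa W_c=0$. The log-concave function $s\mapsto W(s,c+\kappa s)$ has a critical point at $0$, and its second derivative there is $W_{ss}(0,c)$. Thus $W_{ss}(0,c)\le0$, and we let $c\to0$.
\end{proof}

Taking $\ell=1$, we see that $t(u)$ is the only critical point of $A(u,\cdot)$ in the interval where this function is positive, and that
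$$
b(u):=-\partial_s^2A(u,t(u))>0 .
$$
In particular, $t$ and $M$ are smooth. Extend $t$ to $\R^d\setminus\{0\}$ as an odd function homogeneous of degree one, and put
$$
H_u=\{x:x\cdot u=t(u)\},\qquad e(u)=\nabla t(u).
$$
By Euler's identity $e(u)\in H_u$. It is the point where $H_u$ touches the envelope of the maximal hyperplanes.

\begin{lemma}\label{inside}
{\rm(a)} The point $e(u)$ lies in the interior of $K$ for every $u$.

{\rm(b)} For $\nu\in S$ and $\xi\in\nu^\perp\setminus\{0\}$ there is exactly one $\zeta\in\xi+\R\nu$ with $x(\nu)\cdot\zeta=t(\zeta)$. It depends smoothly on $(\nu,\xi)$.

{\rm(c)} If $u,v$ are linearly independent, then $H_u\cap H_v$ meets the interior of $K$.
\end{lemma}

\begin{proof}
(a) Let $u\in S$ and $w\perp u$. The derivative of $A$ with respect to $u$ in the direction $w$ is $-\partial_s\int_{C_s}y\cdot w\,dy$. Differentiating the identity $\partial_sA(u,t(u))=0$ in this direction, we get
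$$
\frac{d^2}{ds^2}\Big|_{s=t(u)}\int_{C_s}(y-e(u))\cdot w\,dy=0 .
$$
If $e(u)$ were not a relative interior point of $K\cap H_u$, the integrand would be nonnegative on $C_{t(u)}$ for some $w\ne0$. This contradicts Lemma \ref{concave}.

(b) The derivative of $x(\nu)\cdot\zeta-t(\zeta)$ with respect to $\zeta$ in the direction $\nu$ is $\nu\cdot(x(\nu)-e(\zeta))$. By (a), it is bounded below by a positive constant.

(c) Suppose not, and take $y\in H_u\cap H_v$. By separation, there is a unit vector $a\in\operatorname{span}(u,v)$ with $a\cdot(y-z)>0$ for all interior points $z$ of $K$. The function $\varphi(\zeta)=y\cdot\zeta-t(\zeta)$ vanishes at all nonzero multiples of $u$ and $v$. By (a), $\partial_a\varphi>0$ on $\R^d\setminus\{0\}$. In particular $\varphi(a)=\partial_a\varphi(a)>0$, so $a$ is parallel to neither $u$ nor $v$. The line $u+\R a$ then contains two distinct zeros of $\varphi$, namely $u$ and a multiple of $v$. But $\varphi$ is strictly increasing on this line.
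\end{proof}

Put $G(u,\nu)=x(\nu)\cdot u-t(u)$ for $u,\nu\in S$. On the set $\{G=0\}$ we have $d_\nu G\ne0$, because $H_u$ is transversal to $\partial K$, and $\nabla_uG=x(\nu)-e(u)\neq0$. Thus, for a weight $a\in C^\infty(S\times S)$, the Radon transform
$$
R_a\phi(u)=\int_S\delta(G(u,\nu))\,a(u,\nu)\,\phi(\nu)\,d\nu
$$
and its adjoint $R_a^*$ act on $C^\infty(S)$. We also put
$$
R\phi=\int_S\delta(G)\,\phi f\,d\nu,\qquad R'\phi=-\int_S\delta'(G)\,\phi f\,d\nu .
$$
The function $R\phi$ is even and $R'\phi$ is odd.

Since $M_K$ and $t_K$ have opposite parities, the pair is encoded by the single function
$$
\Phi(K)=M_K+t_K .
$$
Put $m=(d-2)/2$. Let $\Lambda$ be the operator that multiplies the spherical harmonics of degree $j$ by $(1+j)^m$ if $j$ is even, and by $(1+j)^{m-1}$ if $j$ is odd. Let $P_i$ be the finite list of operators consisting of $\Lambda\pi_e$, $\Lambda\pi_o$ and all $\Lambda\pi_oX_j$. They are bounded from $H^m$ to $L^2$, and their linear span is stable under taking commutators with the fields $X_j$. The term {\it smooth tame} is explained in the Appendix.

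\begin{lemma}\label{lin}
The map $\Phi$ is smooth tame, and its derivative at $K$ is
$$
D_K=R+b^{-1}R'.
$$
Moreover, $\Lambda D_K=\sum_iP_iR_{a_i}$, where the weights $a_i$ are smooth tame functions of $K$.
\end{lemma}

\begin{proof}
The divergence theorem in the hyperplane gives, for $u\in S$,
$$
A_L(u,s)=\frac1{d-1}\int_S\delta(x_L(\nu)\cdot u-s)\;\nu\cdot(x_L(\nu)-su)\,f_L(\nu)\,d\nu .
$$
Fix $K$ and a small $\eta>0$. By Lemma \ref{delta}, the function $\beta(u,s)=A_L(u,t_K(u)+s)$ on $S\times[-\eta,\eta]$ is a smooth tame function of $L$ near $K$. For such $L$ we have $\beta_{ss}<0$, and $\beta_s$ has opposite signs at $s=\pm\eta$. The functions $t_L-t_K$, $M_L$ and $b_L$ are the integrals of $s$, $\beta$ and $-\beta_{ss}$, respectively, against $-\beta_{ss}\,\delta(\beta_s)\,ds$. By the same lemma they are smooth tame.

The formula for $D_K$ follows from (\ref{var}) by differentiating the identities $M(u)=A(u,t(u))$ and $\partial_sA(u,t(u))=0$.

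Let the fields $X_i$ act in the variable $u$. Then $\sum_i(X_iG)^2+G^2=|x(\nu)-e(u)|^2>0$, and $G^2\delta'(G)=0$. Therefore, with $c_i=f\,X_iG/(b\,|x-e|^2)$, we have $b^{-1}f\,\delta'(G)=\sum_ic_iX_i\delta(G)$. This gives
$$
b^{-1}R'=\sum_i\big(R_{X_ic_i}-X_iR_{c_i}\big).
$$
It remains to note that $\Lambda D_K=\Lambda\pi_eR_f+\Lambda\pi_ob^{-1}R'$.
\end{proof}

\section{The case of arbitrary $d$}

We first prove a statement that holds for all bodies. Put
$$
Y=Y_K=\{\psi\in C_e^\infty:R^*\psi=0\}.
$$

\begin{proposition}\label{main}
Let $K\in\K^d$. Then $\dim Y<\infty$, and there is an operator $\F$ of finite rank, with smooth kernel and with range in $Y\oplus C_o^\infty$, such that

{\rm(i)} $\Lambda(D_K+\F)$ is an automorphism of every $H^\alpha$;

{\rm(ii)} the map $\Psi(L)=\Phi(L)+\F(h_L-h_K)$ is a diffeomorphism from a neighborhood of $K$ onto an open subset of $C^\infty(S)$.

\noindent If $D_K$ is injective on $C^\infty(S)$, then one can take $\F=0$.
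\end{proposition}

Steps 1--4 prove the proposition. Steps 5 and 6 show that $D_K$ is injective for the bodies listed in Theorem \ref{coord}.

We use the following standard facts, \cite[Sections 25.2, 25.3]{Ho}. Let $T$ be an elliptic Fourier integral operator of order $\mu$ on a compact manifold, associated with the graph of a homogeneous canonical diffeomorphism of the cotangent bundle minus the zero section. Then $T:H^\alpha\to H^{\alpha-\mu}$ is Fredholm for all $\alpha$. If the amplitude of $T$ is multiplied by a classical symbol, the resulting operator equals $ET$ modulo smoothing operators. Here $E$ is a pseudodifferential operator whose principal symbol is the leading part of the factor, restricted to the canonical relation. These constructions respect smooth dependence on a parameter.

\medskip

{\bf Step 1}. {\it The operator $\Lambda D_K$ is Fredholm on every $H^\alpha$.}

Let $\chi$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
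$$
R^+\phi(u)=\frac1{2\pi}\int_S\int_0^\infty e^{i\lambda G(u,\nu)}\chi(\lambda)\,\phi(\nu)f(\nu)\,d\lambda\,d\nu .
$$
This is a Fourier integral operator of order $\frac12-\frac{d-1}2=-m$. Its canonical relation is parametrized by the triples $(u,\nu,\lambda)$ with $G(u,\nu)=0$ and $\lambda>0$.

The first projection of the relation sends such a triple to $\big(u,\lambda(x(\nu)-e(u))\big)$. It is a diffeomorphism onto $T^*S\setminus0$, because by Lemma \ref{inside}(a) every ray in $H_u$ starting at $e(u)$ crosses $\partial K$ exactly once and transversally. If we identify $S$ with $\partial K$, the second projection sends the triple to $(x(\nu),-\xi)$, where $\xi$ is the component of $\zeta=\lambda u$ orthogonal to $\nu$. It is a diffeomorphism by Lemma \ref{inside}(b). Since $f>0$, the operator $R^+$ is elliptic. Hence $R^+:H^\alpha\to H^{\alpha+m}$ is Fredholm.

Now use $\delta(G)=\frac1{2\pi}\int_\R e^{i\lambda G}d\lambda$ and $G(-u,\nu)=-G(u,\nu)$. Modulo smoothing operators,
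$$
R=(1+J)R^+,\qquad iR'=(1-J)\,\Gamma R^+,
$$
where $\Gamma$ is a pseudodifferential operator of order one with the positive principal symbol $\lambda$. With respect to the splitting into even and odd functions, the map $g\mapsto\big((1+J)g,(1-J)\Gamma g\big)$ has the matrix
$$
\begin{pmatrix}2&0\\ *&\Gamma+J\Gamma J\end{pmatrix}.
$$
The operator $\Gamma+J\Gamma J$ commutes with $J$ and has positive principal symbol. The segment joining it to $\sqrt{1-\Delta}$ consists of elliptic operators commuting with $J$, so it has index zero on odd functions. The matrix is therefore Fredholm of index zero from $H^{\alpha+m}$ to $\pi_eH^{\alpha+m}\oplus\pi_oH^{\alpha+m-1}$. It follows that $\Lambda D_K$ is Fredholm on $H^\alpha$ and has the same index as $R^+$.

\medskip

{\bf Step 2}. {\it The index is zero.}

Join the unit ball to $K$ by the bodies with support functions $1-p+ph_K$, $0\le p\le1$, and let $R_p^+$ be the corresponding operators. Differentiation in $p$ multiplies the amplitude by $i\lambda\,\partial_pG+\partial_pf/f$. Hence
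$$
\partial_pR_p^+=iE_pR_p^++Z_p,
$$
where $E_p$ is a smooth family of first order pseudodifferential operators with real principal symbols, and $Z_p$ is a smooth family of smoothing operators. The hyperbolic equation $\partial_pU_p=iE_pU_p$, $U_0=1$, has a solution consisting of automorphisms of all Sobolev spaces, \cite[Section 23.1]{Ho}. The operator
$$
U_1^{-1}R_1^+-R_0^+=\int_0^1U_p^{-1}Z_p\,dp
$$
is smoothing, so $R_1^+$ and $R_0^+$ have the same index. The operator $R_0^+$ commutes with rotations. It is thus diagonal in a basis of spherical harmonics, and its index is zero.

As $\alpha$ grows, the dimension of the kernel of $\Lambda D_K$ on $H^\alpha$ cannot increase and that of the cokernel cannot decrease. The index is constant, so both dimensions are constant. Consequently, all distributions in $\ker D_K$ and in $W:=\ker D_K^*$ are smooth. These two spaces have the same finite dimension, and the range of $D_K$ is $W^\perp$.

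For even $\psi$ we have $D_K^*\psi=R^*\psi$, so $Y=W\cap C_e^\infty$. The space $Y\oplus\pi_oW$ has the same dimension as $W$, and it meets $W^\perp$ only at zero. Indeed, suppose that $y+\pi_ow\perp W$ with $y\in Y$, $w\in W$. Pairing with $y$ gives $y=0$, and then pairing with $w$ gives $\pi_ow=0$.

We let $\F$ be the orthogonal projection onto $\ker D_K$ followed by an isomorphism onto $Y\oplus\pi_oW$. Then (i) holds.

\medskip

{\bf Step 3}. {\it We compute $R_aR_{a'}^*$.}

Let $\Sigma$ be the compact manifold of triples $(u,\omega,r)$, where $u,\omega$ are orthogonal unit vectors and $r\in\R/2\pi\mathbb Z$. Put
$$
v=u\cos r+\omega\sin r,\qquad q(u,\omega,r)=\frac{t(v)-t(u)\cos r}{\sin r}.
$$
Since $t$ is odd, the numerator vanishes when $\sin r=0$. Thus $q$ is smooth on $\Sigma$, it equals $e(u)\cdot\omega$ when $\sin r=0$, and $t\mapsto q$ is a tame linear map.

The plane $\{x\in H_u:x\cdot\omega=q\}$ is $H_u\cap H_v$ if $\sin r\neq0$, and it contains $e(u)$ otherwise. By Lemma \ref{inside}, it always meets the interior of $K$, so it is transversal to $\partial K$. By Lemma \ref{delta},
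\begin{equation}\label{k}
k(u,\omega,r)=\int_S\delta(G(u,\nu))\,\delta(x(\nu)\cdot\omega-q)\,a(u,\nu)\,a'(v,\nu)\,d\nu
\end{equation}
is a smooth function on $\Sigma$, and it depends on $K,a,a'$ in a smooth tame way.

If $G(u,\nu)=0$, then $G(v,\nu)=(x(\nu)\cdot\omega-q)\sin r$. Also $dv=\sin^{d-2}r\,dr\,d\omega$. Changing the order of integration, we get $R_aR_{a'}^*=T_k$, where
\begin{equation}\label{T}
T_k\psi(u)=\int_{S\cap u^\perp}\int_0^\pi k(u,\omega,r)\,\psi(u\cos r+\omega\sin r)\sin^{d-3}r\,dr\,d\omega .
\end{equation}
The change is justified by the coarea formula on the compact manifold $\{(\nu,v):G(u,\nu)=G(v,\nu)=0\}$. It has dimension $2d-4$, so its $(d-2)$-dimensional subset $v=\pm u$ is negligible.

\medskip

{\bf Step 4}. {\it We prove {\rm(ii)}.}

Keep $\F$ fixed. For $L$ near $K$ put
$$
B_L=\Lambda(D_L+\F),\qquad N_L=B_LB_L^* .
$$
By Lemmas \ref{lin} and \ref{delta}, $B_L$, $B_L^*$ and $N_L$ are smooth tame families of linear maps. By Step 3,
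\begin{equation}\label{N}
N_L=\sum_{i,j}P_iT_{k_{ij}}P_j^*+Z_L .
\end{equation}
Here $Z_L$ collects the terms containing $\F$, so it has finite rank and a smooth kernel. That kernel and the functions $k_{ij}$ are smooth tame functions of $L$.

By Lemma \ref{bound}, $N_L$ depends continuously on $L$ in the operator norm of $L^2$. Since $N_K$ is invertible, $N_L$ has a uniformly bounded inverse on $L^2$ for $L$ near $K$. In particular, $B_L$ maps $L^2$ onto $L^2$. By Step 2, applied to $L$, both $B_L$ and $B_L^*$ have index zero on each $H^\alpha$. They are therefore bijective on $L^2$, then on each $H^\alpha$ with $\alpha\ge0$, and hence on $C^\infty(S)$.

Rotations act on $\Sigma$, and (\ref{T}) shows that $[X_i,T_k]=T_{X_ik}$. Thus an $n$-fold commutator of $N_L$ with the fields $X_i$ is again of the form (\ref{N}), and involves at most $n$ derivatives of the $k_{ij}$ and of the kernel of $Z_L$. By Lemma \ref{bound}, its norm on $L^2$ is at most $C_n(1+\|h_L\|_{n+n_0})$, with $n_0$ independent of $n$.

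Lemma \ref{inverse} now shows that $N_L^{-1}$ is a smooth tame family. So is
$$
(D\Psi(L))^{-1}=B_L^*N_L^{-1}\Lambda .
$$
The Nash--Moser theorem gives (ii), and Proposition \ref{main} is proved.

\medskip

Let $\mathcal G$ be the set of $K$ for which $D_K$ is injective. By the proposition, $\Phi$ is a local diffeomorphism at each $K\in\mathcal G$. In particular, $\mathcal G$ is open.

\medskip

{\bf Step 5}. {\it Centrally symmetric bodies belong to $\mathcal G$.}

A translation of $K$ does not change $D_K$, so assume that $K=-K$. Then $t\equiv0$ and the radial function $\rho$ is even. In the variable $\theta=x(\nu)/|x(\nu)|$, write $\phi f\,d\nu=\mu(\theta)\,d\theta$. Then
$$
R\phi(u)=\int_S\delta(\theta\cdot u)\,\frac{\mu}{\rho}\,d\theta,\qquad
R'\phi(u)=-\int_S\delta'(\theta\cdot u)\,\frac{\mu}{\rho^2}\,d\theta .
$$
By the Funk--Hecke formula, the kernels $\delta(\theta\cdot u)$ and $\delta'(\theta\cdot u)$ act on the harmonics of degree $j$ as nonzero multiples of $C_j^m(0)$ and $(C_j^m)'(0)$, where $C^m_j$ is the Gegenbauer polynomial (compare \cite{MMO}). The first number is nonzero for even $j$ and the second for odd $j$. Hence $D_K\phi=0$ implies that $\mu/\rho$ is odd and $\mu/\rho^2$ is even. Since $\rho$ is even, $\mu=0$.

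\medskip

{\bf Step 6}. {\it The set $\mathcal G$ is dense.}

It is enough to approximate a body $K$ whose support function is a finite sum of spherical harmonics. Let $K^p$ have the support function $1-p+ph_K$, where $p$ runs over an open interval slightly larger than $[0,1]$. Put $N_p=(\Lambda D_{K^p})(\Lambda D_{K^p})^*$.

The integral of a real analytic density over a compact real analytic submanifold depends analytically on the parameters. This is seen by writing the nearby submanifolds as normal graphs over a fixed one. It follows successively that $A$, $t$, $b$, the weights $a_i$, the function $q$ and the functions $k_{ij}$ are real analytic in $p$ and their other variables jointly. By the Cauchy estimates, $p\mapsto k_{ij}$ is analytic with values in $C^l(\Sigma)$ for every $l$. By (\ref{N}) and Lemma \ref{bound}, $N_p$ is an analytic family of Fredholm operators on $L^2$.

An analytic family of Fredholm operators that is invertible at one point is invertible outside a discrete set, \cite[Theorem D.4]{Zw}. By Step 5, $N_0$ is invertible. Hence, for all $p<1$ sufficiently close to $1$, the operator $\Lambda D_{K^p}$ is onto. Having index zero, it is injective, so $K^p\in\mathcal G$.

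\medskip

To finish the proof of Theorem \ref{coord}, note that an isometry $x\mapsto Ox+a$ replaces $t_L(u)$ by $t_L(O^{-1}u)+a\cdot u$. Thus the $L^2$-distance from $t_L$ to the linear functions is the same for congruent bodies. Near $K\in\mathcal G$ we can change this distance while keeping $M_L\equiv M_K$.

\begin{proof}[Proof of Corollary \ref{cor}]
Take the neighborhood $\mathcal U$ given by Theorem \ref{coord}, and put $\mathcal V=\{\tau\in C_o^\infty:M_B+\tau\in\Phi(\mathcal U)\}$. This gives the bijection.

For small $\ve>0$, let $L$ correspond to $\tau(u)=\ve\sum_{j=1}^dC^m_{2j+1}(u_j)$. The summands are spherical harmonics of distinct degrees greater than one. So, if $x\mapsto Ox+a$ preserves $L$, then $a=0$ and $O$ preserves each summand. The $j$th summand attains its maximum only at the $j$th coordinate vector. Hence $O$ is the identity.
\end{proof}

\section{The three-dimensional case}

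Let $K\in\K^3$ be arbitrary, and let $\F$ and $\Psi$ be as in Proposition \ref{main}. The dimension matters only in Step 3, where we use that $m-1<0$. It means that a rapid oscillation of the maximal planes is produced by a much smaller oscillation of the boundary.

\medskip

{\bf Step 1}. {\it Reduction to finitely many equations.}

Put $\mathcal Z=Y\oplus C_o^\infty$. For small $z\in\mathcal Z$ define
$$
K(z)=\Psi^{-1}(\Psi(K)+z),\qquad g(z)=M_{K(z)}-M_K .
$$
The range of $\F$ lies in $\mathcal Z$. Taking even parts, we see that $g(z)\in Y$. Also, every $L$ near $K$ with $M_L\equiv M_K$ is $K(z)$ for some zero $z$ of $g$.

The derivative of $K(\cdot)$ at $0$ in the direction $z$ is $\phi_z=(D_K+\F)^{-1}z$. The function $R\phi_z=Dg(0)z$ belongs to $Y$, and by the definition of $Y$ it is orthogonal to $Y$. So $Dg(0)=0$. Conversely, if $R\phi=0$, then $(D_K+\F)\phi\in\mathcal Z$. Thus $z\mapsto\phi_z$ is a bijection from $\mathcal Z$ onto the kernel of $R$ in $C^\infty(S)$. We put
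$$
Q(z)=D^2g(0)(z,z)\in Y.
$$

\medskip

{\bf Step 2}. {\it The second variation.}

Let $\psi\in C^\infty_e$ satisfy $R^*\psi=\gamma f$ for some constant $\gamma$. The case $\gamma=0$ is that of $\psi\in Y$. By (\ref{var}), $K$ is a critical point of the functional
$$
\mathcal E(L)=\langle\psi,M_L\rangle-\gamma\vol_3(L).
$$
Differentiating along the dilations of $K$, we get
\begin{equation}\label{euler}
2\langle\psi,M_K\rangle=3\gamma\vol_3(K).
\end{equation}

The function $F(y)=\int_S\delta(y\cdot u-t(u))\psi(u)\,du$ is smooth outside the compact set $e(S)$. By Lemma \ref{inside}(a), it is smooth near $\partial K$. Since $R^*\psi(\nu)=f(\nu)F(x(\nu))$, we have $F=\gamma$ on $\partial K$. We claim that the second derivative of $\mathcal E$ along any smooth curve leaving $K$ with velocity $\phi$ is
\begin{equation}\label{hess}
\mathcal H_\psi(\phi)=\int_S\big(\nu\cdot\nabla F(x(\nu))\big)\,\phi^2f\,d\nu+\int_S\psi\,b\,(\pi_oD_K\phi)^2\,du .
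\end{equation}

As $K$ is critical, it is enough to consider the curve $h+\ve\phi$. We mark the corresponding objects by the index $\ve$. From $M_\ve=A_\ve(u,t_\ve)$ and $\partial_sA_\ve(u,t_\ve)=0$ we obtain, at $\ve=0$,
$$
\partial_\ve^2M_\ve(u)=\partial_\ve^2A_\ve(u,t(u))+b(u)\,(\partial_\ve t_\ve(u))^2 .
$$
The last term gives the second integral in (\ref{hess}). Next, by (\ref{var}),
$$
\frac{d}{d\ve}\Big(\int_S\psi(u)A_\ve(u,t(u))\,du-\gamma\vol_3\Big)=\int_S\big(F(x_\ve(\nu))-\gamma\big)\,\phi f_\ve\,d\nu .
$$
At $\ve=0$ the factor $F-\gamma$ vanishes, $\nabla F$ is normal to $\partial K$, and $\nu\cdot\partial_\ve x_\ve=\phi$. One more differentiation gives the first integral in (\ref{hess}), and the claim follows. In particular,
\begin{equation}\label{Q}
\langle\psi,Q(z)\rangle=\mathcal H_\psi(\phi_z),\qquad\psi\in Y,\quad z\in\mathcal Z.
\end{equation}

\medskip

{\bf Step 3}. {\it A regular zero of $Q$.}

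Fix a closed ball $\mathcal B\subset Y$ centered at $0$, so small that $M_K+c>0$ for all $c\in\mathcal B$. (If $Y=\{0\}$, it is one point.) We distinguish two cases.

{\it Case A: $\langle f,\phi_z\rangle\ne0$ for some $z\in\mathcal Z$.} We choose $z_0\in\mathcal Z$ with $\langle f,\phi_{z_0}\rangle<0$, so small that $-Q(z_0)$ is an interior point of $\mathcal B$.

{\it Case B: $\langle f,\phi_z\rangle=0$ for all $z\in\mathcal Z$.} We put $z_0=0$. In this case let $\psi_0\in C^\infty(S)$ solve $(D_K+\F)^*\psi_0=f$. Then $\langle\psi_0,z\rangle=\langle f,\phi_z\rangle=0$ for all $z\in\mathcal Z$. Hence $\psi_0$ is even and $\F^*\psi_0=0$, so that $R^*\psi_0=f$.

In both cases, for $c\in\mathcal B$ and large $\lambda$, consider the odd function
$$
\sigma(u)=\sigma_{\lambda,c}(u)=\Big(\frac{2(M_K(u)+c(u))}{b(u)}\Big)^{1/2}\sin(\lambda u_1),
$$
and put $z_\lambda(c)=z_0+\sigma_{\lambda,c}$. By the Riemann--Lebesgue lemma, as $\lambda\to\infty$,
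$$
\sigma\to0,\qquad b\,\sigma^2\to M_K+c\qquad\text{weakly in }L^2 .
$$
On odd functions $\Lambda$ has order $m-1=-\frac12$, so it is compact there. By part (i) of Proposition \ref{main},
\begin{equation}\label{small}
\|\phi_\sigma\|_0\le C\|\Lambda\sigma\|_0\to0 .
\end{equation}
It follows that $\pi_oD_K\phi_\sigma-\sigma=-\pi_o\F\phi_\sigma\to0$ in $L^2$. Substituting into (\ref{hess}), we find that for every $\psi$ as in Step 2
\begin{equation}\label{limit}
\mathcal H_\psi(\phi_{z_\lambda(c)})\to\mathcal H_\psi(\phi_{z_0})+\langle\psi,M_K+c\rangle .
\end{equation}
The derivatives of $\sigma$ in $c$ are also products of $\sin(\lambda u_1)$ with functions from a compact subset of $C_e^\infty$. So the same argument, applied to the bilinear form of $\mathcal H_\psi$, shows that the convergence in (\ref{limit}) takes place in $C^1(\mathcal B)$.

For $\psi\in Y$ we have $\langle\psi,M_K\rangle=0$ by (\ref{euler}). Thus (\ref{Q}) and (\ref{limit}) give
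$$
Q(z_\lambda(c))\to Q(z_0)+c\qquad\text{in }C^1(\mathcal B,Y).
$$
Hence, for all large $\lambda$, the map $c\mapsto Q(z_\lambda(c))$ has a zero $c_\lambda$ at which its derivative is invertible, and $c_\lambda\to-Q(z_0)$.

\medskip

{\bf Step 4}. {\it Construction of the curve.}

Fix a large $\lambda$. Since $g(0)=0$ and $Dg(0)=0$, the map
$$
(\ve,c)\mapsto\ve^{-2}g(\ve z_\lambda(c))
$$
extends smoothly to $\ve=0$, where it equals $\frac12Q(z_\lambda(c))$. By the finite-dimensional implicit function theorem, it vanishes along a smooth curve $c(\ve)$ with $c(0)=c_\lambda$. Put
$$
K_\ve=K\big(\ve z_\lambda(c(\ve))\big).
$$
Then $K_0=K$ and $M_{K_\ve}\equiv M_K$. The initial velocity of this curve is $\phi=\phi_{z_\lambda(c_\lambda)}$.

Let $V(\ve)=\vol_3(K_\ve)$, so that $V'(0)=\langle f,\phi\rangle$. In Case A, this number tends to $\langle f,\phi_{z_0}\rangle<0$ as $\lambda\to\infty$, by (\ref{small}). In Case B, $V'(0)=0$, and we apply Step 2 with $\psi=\psi_0$ and $\gamma=1$. Since $M_{K_\ve}$ does not change and $c_\lambda\to0$, formulas (\ref{limit}) and (\ref{euler}) give
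$$
-V''(0)=\mathcal H_{\psi_0}(\phi)\to\langle\psi_0,M_K\rangle=\tfrac32\vol_3(K)>0 .
$$
In either case, if $\lambda$ was chosen large enough, $V$ is strictly decreasing on some interval $[0,\ve_0)$.

Finally, for small $\ve>0$ the derivative of $c\mapsto g(\ve z_\lambda(c))$ at $c(\ve)$ is invertible. So $Dg$ is onto $Y$ at the point $\ve z_\lambda(c(\ve))$. Near this point we can solve $g=0$ for $\dim Y$ of the coordinates, treating the others as parameters. Thus $g^{-1}(0)$ is there a smooth submanifold of finite codimension in $\mathcal Z$. By Step 1, this proves Theorem \ref{three}.

\section{Appendix}

We use the terminology of Hamilton, \cite{Ha}. Consider spaces of smooth functions on compact manifolds, possibly with boundary, and products of such spaces. A continuous map $P$ defined on an open set in one of them is {\it tame} if near each point
$$
\|P(h)\|_n\le C_n(1+\|h\|_{n+n_0})\qquad\text{for all }n,
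$$
with $n_0$ independent of $n$. The Sobolev norms and the $C^n$ norms give the same notion. A map is {\it smooth tame} if it is smooth and all its derivatives are tame. Nonlinear differential operators are smooth tame, and so are compositions of smooth tame maps. A family of linear maps $N_h$ is called tame, or smooth tame, if the map $(h,\psi)\mapsto N_h\psi$ is.

We need two results. First, if a smooth tame family of linear bijections has a tame family of inverses, then the latter is smooth tame, \cite[Theorem II.3.1.1]{Ha}. The second is the Nash--Moser theorem, \cite[Theorem III.1.1.1]{Ha}: if $P$ is smooth tame, $DP(h)$ is bijective for all $h$ in an open set, and the inverses form a smooth tame family, then $P$ is locally invertible there, with smooth tame local inverses.

\begin{lemma}\label{delta}
Let $\Omega$ be a compact manifold. Consider the smooth maps $G:\Omega\times S\to\R^j$ such that $d_\nu G(y,\nu)$ is surjective whenever $G(y,\nu)=0$, and the functions $a\in C^\infty(\Omega\times S)$. Then
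$$
I(G,a)(y)=\int_S\delta(G(y,\nu))\,a(y,\nu)\,d\nu
$$
defines a smooth tame map into $C^\infty(\Omega)$. The same holds if $S$ is replaced by a compact interval at whose endpoints $G$ does not vanish.
\end{lemma}

\begin{proof}
We work in a small $C^2$-neighborhood of a given $G_0$. There $I$ is continuous into $C(\Omega)$, and $\|I(G,a)\|_{C^0}\le C\|a\|_{C^0}$. Fix a cutoff function $\chi$ that equals $1$ near $\{G_0=0\}$ and is supported where $d_\nu G_0$ is surjective. Given a variation $(\dot G,\dot a)$, put
$$
\Xi=\chi\,(d_\nu G)^*\big(d_\nu G\,(d_\nu G)^*\big)^{-1}\dot G .
$$
This is a vector field in the variable $\nu$, and $\Xi G=\dot G$ near $\{G=0\}$. Integration by parts shows that the variation of $I$ is
\begin{equation}\label{dI}
I\big(G,\dot a-\operatorname{div}_\nu(a\,\Xi)\big).
\end{equation}

This applies in particular to derivatives in $y$. Iterating, we write an $n$th derivative of $I(G,a)$ as $I(G,a_n)$. Here $a_n$ is a sum of terms, each the product of a bounded factor, a derivative of $a$, and some derivatives of $dG$, of total order at most $n$. By the interpolation inequalities,
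$$
\|I(G,a)\|_{C^n}\le C_n\big(\|a\|_{C^n}+\|G\|_{C^{n+1}}\|a\|_{C^0}\big).
$$
The same representation gives the continuity into $C^n(\Omega)$. Hence $I$ is tame. By (\ref{dI}), its derivative is the composition of $I$ with a nonlinear differential operator. By induction, all derivatives of $I$ exist and are tame.
\end{proof}

\begin{lemma}\label{bound}
There are $l$ and $C$, depending only on $d$, such that the operator {\rm(\ref{T})} satisfies
$$
\|T_k\psi\|_m\le C\|k\|_{C^l(\Sigma)}\|\psi\|_{-m}.
$$
\end{lemma}

\begin{proof}
Split $k$ by a partition of unity in $r\in[0,\pi]$. The part supported away from $0$ and $\pi$ gives an operator with a smooth kernel. The substitution $(\omega,r)\mapsto(-\omega,\pi-r)$ turns the part near $\pi$ into a part near $0$, applied to $J\psi$. So we may assume that $r$ is small on the support of $k$, and work in a coordinate chart.

The kernel of $T_k$ is $k/\sin r$. Write it in the chart as $\kappa(u,y)$, where $y=u-v\in\R^{d-1}$. Both $\omega$ and $r/|y|>0$ are smooth functions of $u$, $y/|y|$ and $|y|$. Therefore
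$$
|\partial_u^\beta\partial_y^\gamma\kappa(u,y)|\le C_{\beta\gamma}\|k\|_{C^{|\beta|+|\gamma|}}\,|y|^{-1-|\gamma|}.
$$
Cut $\kappa$ smoothly into pieces $\kappa_j$ supported where $|y|\sim2^{-j}$. Their Fourier transforms in $y$ satisfy, for every $n$,
$$
|\partial_u^\beta\partial_\xi^\gamma\widehat\kappa_j(u,\xi)|\le C\|k\|_{C^{|\beta|+n}}\,2^{-j(d-2+|\gamma|)}(1+2^{-j}|\xi|)^{-n}.
$$
Since $d-2>0$, summation over $j$ shows that $\widehat\kappa$ is a symbol of order $2-d=-2m$. Each of its seminorms is bounded in terms of finitely many derivatives of $k$. The lemma follows from the Sobolev continuity of pseudodifferential operators, \cite[Section 18.1]{Ho}.
\end{proof}

\begin{lemma}\label{inverse}
Let $N_h$ be a smooth tame family of linear bijections of $C^\infty(S)$ with $\|\psi\|_0\le C\|N_h\psi\|_0$. Suppose that, for every $j$, all $j$-fold commutators of $N_h$ with the fields $X_i$ have norm at most $C_j(1+\|h\|_{j+n_0})$ on $L^2$. Then $N_h^{-1}$ is a smooth tame family.
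\end{lemma}

\begin{proof}
We may assume that $\|h\|_{n_0+1}$ is bounded. The norm $\|\psi\|_n$ is equivalent to the sum of the norms $\|X_{i_1}\cdots X_{i_p}\psi\|_0$, $p\le n$. Apply the $L^2$ estimate to these functions and commute $N_h$ with the fields. We get
$$
\|\psi\|_n\le C_n\Big(\|N_h\psi\|_n+\sum_{j=1}^n(1+\|h\|_{j+n_0})\|\psi\|_{n-j}\Big).
$$
By interpolation, for $1\le j\le n$,
$$
\|h\|_{j+n_0}\|\psi\|_{n-j}\le C_n\big(\|h\|_{n_0+1}\|\psi\|_{n-1}+\|h\|_{n+n_0}\|\psi\|_0\big).
$$
Induction on $n$ now gives
$$
\|N_h^{-1}\varphi\|_n\le C_n\big(\|\varphi\|_n+\|h\|_{n+n_0}\|\varphi\|_0\big).
$$
This estimate and the identity
$$
N_h^{-1}\varphi-N_{h'}^{-1}\varphi'=N_h^{-1}\big(\varphi-N_hN_{h'}^{-1}\varphi'\big)
$$
show that $(h,\varphi)\mapsto N_h^{-1}\varphi$ is continuous. So the family of inverses is tame, and hence smooth tame.
\end{proof}

\end{document}
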